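\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\coker}{\operatorname{coker}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title{The Weinstein Conjecture for Punctured Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Remove finitely many points from a closed contact $3$--manifold that is neither $\Sp^3$ nor a connected sum of copies of $\Sp^1\times\Sp^2$ and $\T^3$. We prove that every complete Reeb flow on what remains has a closed orbit, with no condition near the punctures. This answers a question of del Pino and Presas in the negative, and we give such examples in all dimensions. For the standard sphere the statement fails: the standard contact $\R^{2n+1}$ carries a complete, ergodic Reeb flow of finite volume without closed orbits.
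\end{abstract}

\maketitle

\section{Introduction}

According to the \textbf{Weinstein conjecture} \cite{Wei}, every Reeb flow on a closed contact manifold has a closed orbit. Rabinowitz \cite{Ra} proved it for star--shaped hypersurfaces, Hofer \cite{Ho} for overtwisted $3$--manifolds, and Taubes \cite{Ta07} for all $3$--manifolds. In higher dimensions it remains open; see \cite{Hu26}.

On open manifolds it is false. Del Pino and Presas \cite[Section 3.1]{dPP} showed that every open contact manifold has a Reeb vector field without closed orbits. Their vector fields need not be complete, and they asked whether a complete one can always be found.

We show that the answer is no. In dimension $3$, completeness alone is enough for Taubes' theorem to survive on almost every punctured manifold. The terms used below are defined in Section \ref{sec:notions}; finite sets, in particular, are \textsl{small}.

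\begin{theorem} \label{thm:main}
Let $(Y,\xi)$ be a closed connected contact $3$--manifold and let $C\subset Y$ be a small compact set. Assume that $Y$ is neither $\Sp^3$ nor a connected sum of copies of $\Sp^1\times\Sp^2$ and $\T^3$. Then every complete Reeb flow on $(Y\setminus C,\xi)$ has a closed orbit that is non--contractible in $Y$.
\end{theorem}

The contact structure may be tight or overtwisted, and the contact form may oscillate or blow up near $C$ in any way. Earlier existence results on open manifolds control the geometry at infinity. They assume growth conditions \cite{BPV,SZ}, invariant ends \cite{MO}, a compact quotient \cite{BWZ}, or an ambient closed foliated manifold \cite{dPP}.

The sphere has to be excluded, because $\R^3$ with its linear Reeb flow is a punctured sphere. That flow has no recurrence, so one might hope that finite volume would bring closed orbits back. For comparison, by Brouwer's theorem an orientation preserving homeomorphism of the plane that preserves a finite area has a fixed point. Our second result shows that there is no such statement for Reeb flows.

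\begin{theorem} \label{thm:example}
For every $n\geq1$, the standard contact structure on $\R^{2n+1}$ has a contact form such that:
\begin{itemize}
\item[i.] its volume is finite;
\item[ii.] its Reeb flow is complete and ergodic;
\item[iii.] no forward or backward orbit is bounded. In particular, no orbit is closed.
\end{itemize}
\end{theorem}

Equivalently, there is a star--shaped hypersurface in $\R^{2n+2}$ that meets every ray but one, encloses finite volume, has a complete Reeb flow, and has no closed characteristic. The behaviour is different from that of forms which are standard outside a compact set, studied in \cite{EH,GRZ}.

The answer to the question of del Pino and Presas is negative in every dimension, and also for ends that are not punctures.

\begin{theorem} \label{thm:higher}
Let $Q$ be a connected manifold of dimension at least $2$, and let $S^*Q$ be its cosphere bundle with the canonical contact structure.
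\begin{itemize}
\item[i.] If $Q$ is closed, $\pi_1(Q)\neq1$ and $C\subset S^*Q$ is small, every complete Reeb flow on $S^*Q\setminus C$ has a closed orbit.
\item[ii.] If $Q$ is open and some compact set meets all the loops in some non--trivial free homotopy class, every complete Reeb flow on $S^*Q$ has a closed orbit.
\end{itemize}
\end{theorem}

For geodesic flows, statements like ii.\ are classical \cite{Th}.

Section \ref{sec:example} proves Theorem \ref{thm:example}. The form is a limit of conjugates of the standard one, in the manner of Anosov and Katok \cite{AK}. We alternate two operations. The first is related to the plugs of small volume in \cite{ABHS,Sa}. The second is related to symplectic wrapping \cite{Sc} and to cutting and stacking \cite{AOW}.

Theorem \ref{thm:main} is proved in Sections \ref{sec:selectors} and \ref{sec:main}. One wants to modify the form near $C$, find a closed orbit in $Y$, and use completeness to see that it avoids the modification. This requires a bound on the period that is independent of the modification. The spectral invariants of embedded contact homology give no such bound as they stand, since they can diverge when the form grows near $C$. We close up the puncture with an ellipsoid, show that the divergent part is accounted for by the closed orbits of the ellipsoid, and subtract it. The argument combines spectrality with Sard's theorem, as in Irie's closing lemma \cite{Ir}. Related algebraic constructions are sutured embedded contact homology \cite{CGHH}, Wang's connected sum formula \cite{Wa} and selective symplectic homology \cite{Ul}, but we use none of them. Section \ref{sec:higher} proves Theorem \ref{thm:higher}.

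\section{The notions involved} \label{sec:notions}

Contact manifolds have dimension $2n+1\geq3$. Contact structures are cooriented, and contact forms and contact maps respect the coorientation.

\subsection{Contact forms}

Given two contact forms for the same structure, we write $\alpha\leq\beta$ if $\alpha=f\beta$ with $f\leq1$. A contact form is \textbf{complete} if its Reeb flow is defined for all time. The flow preserves the \textbf{volume} $\mu_\alpha=\alpha\wedge d\alpha^n/n!$. A map that preserves given contact forms is \textbf{strict}.

Closed orbits may be multiply covered. The \textbf{total action} of a finite collection of closed orbits, with repetitions allowed, is the sum of their periods. The following consequence of Sard's theorem holds, with the same proof, in every dimension.

\begin{lemma} \emph{(\cite[Lemma 2.2]{Ir})} \label{lem:sard}
For a contact form on a closed manifold, the set of total actions has Lebesgue measure zero.
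\end{lemma}

\subsection{The standard contact space}

On $\R^{2n+1}=\R^{2n}\times\R$ we use coordinates $(w,z)$, with $w=(x_1,y_1,\dots,x_n,y_n)$, and we let $\pi(w,z)=w$. Put
\[ \lambda_0=\tfrac12\sum_j(x_jdy_j-y_jdx_j),\qquad \alpha_0=dz+\lambda_0,\qquad \rho=\tfrac12|w|^2 . \]
Then $\xi_{st}=\ker\alpha_0$, the Reeb field is $\partial_z$, and $\mu_{\alpha_0}$ is Lebesgue measure. The complement of a point in the standard $\Sp^{2n+1}$ is contactomorphic to $(\R^{2n+1},\xi_{st})$, so we write $\Sp^{2n+1}=\R^{2n+1}\cup\{\infty\}$.

A function $H$ defines a contact vector field $X_H$ by $\alpha_0(X_H)=H$. If $H>0$, this is the Reeb field of $\alpha_0/H$. One has
\begin{equation} \label{eq:XH}
\mathcal{L}_{X_H}\alpha_0=(\partial_zH)\,\alpha_0,\qquad dH(X_H)=H\,\partial_zH,\qquad dz(X_H)=H-\tfrac12\,w\cdot\nabla_wH.
\end{equation}
The flow of $X_z$ is the \textbf{dilation} $\delta_t(w,z)=(e^{t/2}w,e^tz)$, and $\delta_t^*\alpha_0=e^t\alpha_0$.

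\begin{lemma} \label{lem:disc}
Let $B\subset\R^{2n+1}$ be a compact neighbourhood of the origin with $\delta_t(B)\subset B$ for $t\leq0$. Any two contact embeddings of $B$ into a connected contact manifold of dimension $2n+1$ differ by an ambient contactomorphism.
\end{lemma}
\begin{proof}
Precomposing an embedding with $\delta_t$, $t\leq0$, gives an isotopy of contact embeddings, and such isotopies extend to the ambient manifold. This reduces the claim to an arbitrarily small ball, where it is the contact disc theorem. See \cite[Section 2.6]{Ge} for both facts.
\end{proof}

\begin{definition}
A \textbf{Darboux chart} in $(Y,\xi)$ is the image of a codimension $0$ contact embedding of $(\R^{2n+1},\xi_{st})$. A compact set $C\subset Y$ is \textbf{small} if it is contained in a union of finitely many disjoint Darboux charts.
\end{definition}

Finite sets are small, and so is the preimage of a small set in a finite cover. If $Y$ is connected, a small set can be moved into any non--empty open set by a contactomorphism. To see this, contract its pieces by dilations and then move the centres of the charts.

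\subsection{Action selectors}

\begin{definition}
An \textbf{action selector} on a closed contact manifold $(Y,\xi)$ assigns a number $c(\beta)>0$ to each contact form $\beta$ for $\xi$, in such a way that:
\begin{itemize}
\item[(S1)] $c(\beta)\leq c(\beta')$ if $\beta\leq\beta'$;
\item[(S2)] $c(s\beta)=s\,c(\beta)$ for constants $s>0$;
\item[(S3)] $c(\beta)$ is the total action of a finite collection of closed orbits of $\beta$, at least one of which is non--contractible in $Y$.
\end{itemize}
\end{definition}

By (S1) and (S2), $|\log c(e^h\beta)-\log c(\beta)|\leq\max|h|$. Hence $c$ is locally Lipschitz along smooth families of forms.

In dimension $3$, selectors come from embedded contact homology $ECH(Y,\xi,\Gamma)$, $\Gamma\in H_1(Y;\Z)$, which we take with $\Z/2$ coefficients. We need two known facts about it.

\begin{proposition} \emph{(\cite{Hu11}; see also \cite{CH,Ir})} \label{prop:ech}
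Let $(Y,\xi)$ be a closed connected contact $3$--manifold. Each non--zero $\sigma\in ECH(Y,\xi,\Gamma)$ has a spectral invariant $c_\sigma$ that satisfies \emph{(S1)} and \emph{(S2)}. Moreover, $c_\sigma(\beta)$ is the total action of a collection of closed orbits whose homology classes add up to $\Gamma$.
\end{proposition}

For degenerate forms, $c_\sigma$ is defined by continuity and the last property persists by Arzel\`a--Ascoli. If $\Gamma\neq0$, then $c_\sigma$ is an action selector.

\begin{proposition} \label{prop:nonzero}
Let $(Y,\xi)$ be a closed connected contact $3$--manifold. If $H_1(Y;\Z)$ has torsion, or if the Thurston norm of $Y$ is not identically zero, then $ECH(Y,\xi,\Gamma)\neq0$ for some $\Gamma\neq0$.
\end{proposition}
\begin{proof}
The classes $\Gamma$ correspond bijectively to spin$^c$ structures. The group $ECH(Y,\xi,\Gamma)$ is isomorphic to the monopole Floer cohomology of the corresponding spin$^c$ structure \cite{Ta10}, and to its Heegaard Floer homology $HF^+(-Y)$ \cite{CGH,KLT}. It is non--zero for every spin$^c$ structure with torsion first Chern class \cite[Corollary 35.1.3]{KM}. There is always one such structure, and there are at least two if $H_1$ has torsion.

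The Chern classes of the spin$^c$ structures with non--zero Floer homology determine the Thurston norm \cite{OS,Ni}. If the norm is not identically zero, one of these classes is therefore not torsion. In both cases at least two classes $\Gamma$ have non--zero homology.
\end{proof}

\section{An aperiodic example of finite volume} \label{sec:example}

\begin{definition}
A contact form $\alpha$ for $\xi_{st}$ is \textbf{straight} if $\alpha=\phi^*\alpha_0$ for some diffeomorphism $\phi$ of $\R^{2n+1}$. We call $\phi$ a \textbf{chart} for $\alpha$.
\end{definition}

Straight forms are complete and have no bounded forward or backward orbits. For a compactly supported continuous function $F$ on $\R^{2n+1}$, we write $\overline F(w)=\int F(w,z)\,dz$.

\subsection{Compression}

The first operation removes almost all the volume of an open set.

\begin{lemma} \label{lem:compress}
Let $U\subset\{|z|<A\}$ be a bounded open set and let $\varepsilon>0$. Let $F_1,\dots,F_m$ be compactly supported continuous functions that vanish on $U$. There is a straight form $\alpha$, equal to $\alpha_0$ outside a compact subset of $U$, such that:
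\begin{itemize}
\item[i.] $\mu_\alpha(U)<\varepsilon$;
\item[ii.] for all $w$ and $j$, the integral of $F_j$ along the $\alpha$--orbit through $(w,-A)$ differs from $\overline{F_j}(w)$ by less than $\varepsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose a compact set $U'\subset U$ with $\mu_{\alpha_0}(U\setminus U')<\varepsilon/3$. Fix a small $r_0>0$. By Vitali's covering theorem there are finitely many disjoint closed balls $D_i\subset\pi(U)$ of radius less than $r_0$, and smaller concentric balls $D_i'$, such that the part of $U$ not lying over $\bigcup D_i'$ has volume less than $\varepsilon/3$.

Let $w_i$ be the centre of $D_i$. On the column $D_i\times\R$ we use the coordinates
\[ w'=w-w_i,\qquad z'=z+\tfrac12\,d\lambda_0(w_i,w),\qquad \rho'=\tfrac12|w'|^2 . \]
In them $\alpha_0$ has the same expression as before. Call the level sets of $z'$ in the column \textsl{slices}. Their diameter is $O(r_0)$, uniformly in $i$. So for $r_0$ small, every slice that meets $U'$ is contained in $U$.

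Choose $\chi_i(z')\geq0$ with compact support in the open set of heights whose slice lies in $U$, and equal to $1$ at the heights whose slice meets $U'$. Choose a non--increasing function $b_i(\rho')\geq0$, equal to $1$ on $D_i'$ and to $0$ near $\partial D_i$. Define
\[ H=1+M\,b_i(\rho')\,\chi_i(z') \quad\text{on } D_i\times\R, \]
and $H=1$ elsewhere. Put $\alpha=\alpha_0/H$. Since $\mu_\alpha=H^{-n-1}\mu_{\alpha_0}$, we have
\[ \mu_\alpha(U)\leq 2\varepsilon/3+(1+M)^{-n-1}\mu_{\alpha_0}(U). \]
This gives i.\ for $M$ large.

The Reeb field equals $\partial_z$ outside a compact set, so its flow $\Phi^t$ is complete. Each column is invariant, and in it Equation \eqref{eq:XH} gives
\[ \dot z'=H-\rho'\,\partial_{\rho'}H\geq1 . \]
Therefore every orbit crosses $\{z=-A\}$ exactly once, and transversely. The map $(w,z)\mapsto\Phi^{z+A}(w,-A)$ is then a diffeomorphism, and it pulls $\alpha$ back to $\alpha_0$. Thus $\alpha$ is straight.

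For ii., we may assume that $w\in D_i$, since otherwise the orbit is the vertical line over $w$. The orbit and this line both cross each slice once. On the slices contained in $U$ the function $F_j$ vanishes, and on all the others $\dot z'=1$. So both integrals have the form $\int F_j(p(z'))\,dz'$, with $p(z')$ in the slice of height $z'$. By uniform continuity their difference tends to $0$ with $r_0$, uniformly in $w$ and $M$.
\end{proof}

\subsection{Winding}

The second operation rearranges a compact set so that it is met by few orbits, and so that those orbits are evenly spread through it.

\begin{lemma} \label{lem:wind}
Let $K\subset\R^{2n+1}$ be compact and let $\varepsilon>0$. Let $F_1,\dots,F_m$ be continuous functions that vanish outside $K$ and have integral zero. There is a contactomorphism $\psi$ of $\R^{2n+1}$, strict near $K$, such that:
\begin{itemize}
\item[i.] $\pi(\psi(K))$ has volume less than $\varepsilon$;
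\item[ii.] $\|\overline{F_j\circ\psi^{-1}}\|_{L^1}<\varepsilon$ for all $j$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $v=x_1$, $u=y_1$, $\zeta=z-\frac12x_1y_1$, and let $w'$ stand for the other coordinates of $\R^{2n}$. Then $\alpha_0=d\zeta+v\,du+\lambda_0'$, where $\lambda_0'$ is the part of $\lambda_0$ involving $w'$.

We first reduce to the case where
\begin{equation} \label{eq:rows}
\int\Big|\int\overline{F_j}(u,v,w')\,du\Big|\,dv\,dw'<\varepsilon/2\qquad\text{for all }j.
\end{equation}
Take a fine cubical grid in $\R^{2n}$ and shrink its cubes slightly, so that they become disjoint. Let $G_j$ be zero off the shrunken cubes and equal, on each of them, to the average of $\overline{F_j}$ over the original cube. We can arrange that $\|G_j-\overline{F_j}\|_{L^1}<\varepsilon/2$. Only finitely many cubes matter, and the values of $G_j$ on them add up to zero.

These cubes can be moved by translations, while staying disjoint, until they form a row parallel to the $u$--axis. Indeed, first spread their centres far apart by a homothety, and then follow a suitably enlarged path in the configuration space of points. Cutting off linear Hamiltonians realises this motion by a Hamiltonian diffeomorphism $\varphi$. Then $\int G_j\circ\varphi^{-1}\,du$ vanishes identically. A strict contactomorphism lifting $\varphi$ replaces $\overline{F_j}$ by $\overline{F_j}\circ\varphi^{-1}$, so after applying it \eqref{eq:rows} holds.

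Now choose $A$ so that $K$ lies in the interior of the box
\[ B=\{|u|,|v|,|w'|,|\zeta|\leq A\}. \]
In the target, use polar coordinates in the $(x_1,y_1)$--plane: the enclosed area $a>0$ and the angle $\theta\in\R/\Z$. In them $\alpha_0=dz+a\,d\theta+\lambda_0'$. For an integer $\ell\geq1$, define $\iota_\ell:B\to\R^{2n+1}$ by keeping $w'$ and setting
\[ a=3A+v/\ell,\qquad \theta=\ell u \bmod 1,\qquad z=\zeta-3A\ell u . \]
Substitution gives $\iota_\ell^*\alpha_0=\alpha_0$. If two points have the same image, their $u$--coordinates differ by $k/\ell$ and their $\zeta$--coordinates differ by $3Ak$, for some $k\in\Z$. This forces $k=0$. So $\iota_\ell$ is a strict embedding, and by Lemma \ref{lem:disc} it extends to a contactomorphism $\psi$.

The set $\pi(\psi(K))$ is contained in $\{|a-3A|\leq A/\ell,\ |w'|\leq A\}$, whose volume is $O(1/\ell)$. Since $da=dv/\ell$,
\[ \|\overline{F_j\circ\psi^{-1}}\|_{L^1}=\int\!\!\int_0^1\Big|\frac1\ell\sum_{k\in\Z}\overline{F_j}\Big(\frac{\theta+k}{\ell},v,w'\Big)\Big|\,d\theta\,dv\,dw' . \]
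The integrand involves Riemann sums, so this converges to the left side of \eqref{eq:rows} as $\ell\to\infty$. Any large $\ell$ works.
\end{proof}

\subsection{Constructing the form}

\begin{proof}[Proof of Theorem \ref{thm:example}]
We construct straight forms $\alpha_k$ and compact sets $K_k$, for $k\geq1$. We begin with $\alpha_1=\alpha_0$ and the closed unit ball. Once $\alpha_k$ and $K_k$ are known, fix a sequence $(F_{k,i})_{i\geq1}$ that is uniformly dense among the continuous functions that vanish outside $K_k$ and have zero $\mu_{\alpha_k}$--integral. With $\varepsilon=2^{-k}$, we require the following.
\begin{itemize}
\item[(a)] $\alpha_{k+1}=\alpha_k$ near $K_k$, and $K_{k+1}$ contains $K_k$ and the ball of radius $k$.
\item[(b)] $\mu_{\alpha_{k+1}}(K_{k+1})\leq\mu_{\alpha_k}(K_k)+(2k+2)\varepsilon$.
\item[(c)] The $\alpha_{k+1}$--orbit of a point of $K_k$ stays in $K_{k+1}$ for $|t|\leq k$.
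\item[(d)] If $h:K_{k+1}\to[-1,1]$ is measurable and constant along the orbit segments contained in $K_{k+1}$, then $|\int F_{j,i}\,h\,d\mu_{\alpha_{k+1}}|\leq2\varepsilon$ for all $i,j\leq k$.
\end{itemize}

Let $K'$ be the union of $K_k$ and the closed ball of radius $k$. In a chart for $\alpha_k$, apply Lemma \ref{lem:compress} to the complement of $K_k$ in a bounded open neighbourhood of $K'$. We obtain a straight form $\alpha'$, equal to $\alpha_k$ near $K_k$, with $\mu_{\alpha'}(K')\leq\mu_{\alpha_k}(K_k)+\varepsilon$.

Next, in a chart for $\alpha'$, apply Lemma \ref{lem:wind} to $K'$ and to the functions $F_{j,i}$ with $i,j\leq k$. We obtain a straight form $\alpha''$ that equals $\alpha'$ near $K'$, and a chart for $\alpha''$ in which
\[ K'\subset P\times(-A,A),\qquad \|\overline{F_{j,i}}\|_{L^1}<\varepsilon . \]
Here $P$ is a finite union of open cubes, of total volume less than $\varepsilon$.

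In this chart, apply Lemma \ref{lem:compress} to $U=(P\times(-A,A))\setminus K'$ and to the same functions. Call the resulting form $\alpha_{k+1}$, and let $K_{k+1}$ be the closure of $P\times(-A-k,A+k)$. Properties (a) and (b) follow from the construction. Every orbit that meets $P\times(-A,A)$ enters it through the bottom, leaves it through the top, and is vertical outside it. This gives (c). It also shows that $K_{k+1}$ is a union of orbit segments, one through each point $(w,-A)$ with $w$ in the closure of $P$. By Fubini and Lemma \ref{lem:compress}.ii,
\[ \Big|\int F_{j,i}\,h\,d\mu_{\alpha_{k+1}}\Big|\leq\int_P\big(|\overline{F_{j,i}}(w)|+\varepsilon\big)\,dw\leq2\varepsilon , \]
which is (d).

By (a), there is a contact form $\alpha$ for $\xi_{st}$ that agrees with $\alpha_k$ near $K_k$ for every $k$. Its volume is finite by (b), and it is complete by (c). A bounded forward or backward orbit would lie in some $K_k$. It would then be a bounded half--orbit of the straight form $\alpha_k$, which is impossible.

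Finally, let $h$ be a bounded measurable invariant function. Letting $k\to\infty$ in (d) gives $\int F_{j,i}\,h\,d\mu_\alpha=0$ for all $i,j$. By density, $h$ is orthogonal to every compactly supported continuous function of zero mean. So $h$ is constant almost everywhere, and the flow is ergodic.
\end{proof}

\section{Action selectors on a punctured manifold} \label{sec:selectors}

Throughout this section, $(Y,\xi)$ is a closed connected contact manifold of dimension $2n+1$ with an action selector $c$. Our goal is Proposition \ref{prop:bound}, a bound on periods for forms on the punctured manifold.

\subsection{Setup}

On $\R^{2n+1}$ consider the function
\[ g=\tfrac12\log(\rho^2+z^2),\qquad g(0)=-\infty . \]
It satisfies $g\circ\delta_t=g+t$. Each set $\{g\leq r\}$ is a compact ball that meets vertical lines in intervals.

The complement of the origin in $\Sp^{2n+1}=\R^{2n+1}\cup\{\infty\}$ is contactomorphic to $\R^{2n+1}$. We can therefore identify $\{g>-1\}\cup\{\infty\}$ with an open subset of a Darboux chart of $Y$. Let $p\in Y$ be the point corresponding to $\infty$, and put
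\[ N=Y\setminus\{p\},\qquad N_r=N\setminus\{g>r\}\quad(r\geq0). \]
The compact sets $N_r$ exhaust $N$. Every loop that is non--contractible in $Y$ meets $N_0$.

\begin{definition}
We denote by $\mathcal{B}$ the set of contact forms for $\xi$ on $N$ that equal $\alpha_0$ on $\{g\geq r\}$ for some $r$.
\end{definition}

All closed orbits of such a form lie in $N_r$. Indeed, a point outside $N_r$ escapes along a vertical line in at least one time direction.

\subsubsection{Dilating the end}

Fix a smooth non--decreasing function $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[3,\infty)$ and $\chi'\leq1/2$. For $r\geq0$, let $\psi^r_t$ be the flow on $N$ given by the contact Hamiltonian $\chi(g-r)\,z$ on the end and by the identity on $N_r$.

\begin{lemma} \label{lem:dilate}
The flow $\psi^r_t$ is complete. For $t\geq0$ it equals $\delta_t$ on $\{g\geq r+3\}$, and on $\{g\geq r\}$ it satisfies
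\[ \alpha_0\leq(\psi^r_t)^*\alpha_0\leq2e^t\alpha_0 . \]
\end{lemma}
\begin{proof}
Write $\chi$ for $\chi(g-r)$. The generating vector field is
\[ \chi X_z+z\chi'\,(X_g-g\,\partial_z). \]
The second term annihilates $g$ by Equation \eqref{eq:XH}, and $dg(X_z)=1$. So $\dot g=\chi$ along the flow, which proves completeness and the assertion about $\delta_t$.

The logarithm of the conformal factor is the integral along the flow of
\[ \kappa=\partial_z(\chi z)=\chi+\chi'\,\frac{z^2}{\rho^2+z^2} . \]
We have $\kappa\geq0$ everywhere, and $\kappa\leq1$ where $\chi\leq1/2$. Where $\chi>1/2$, we have $\kappa\leq1+\chi'=1+\frac{d}{dt}\log\chi$. Since $\chi$ is non--decreasing along the flow, the integral of $\kappa$ over $[0,t]$ is at most $t+\log2$.
\end{proof}

\subsubsection{Closing the end}

An ellipsoid with rationally independent axes gives a contact form on $\Sp^{2n+1}$ with finitely many simple closed orbits. Take a strict Darboux neighbourhood of a point that lies on none of them. After multiplying the form by a large constant, we may assume that this neighbourhood contains a copy of $(\{g\leq5\},\alpha_0)$. By Lemma \ref{lem:disc}, we obtain a contact form $\eta$ on $\R^{2n+1}\cup\{\infty\}$ such that:
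\begin{itemize}
\item $\eta=\alpha_0$ on $\{g\leq5\}$;
\item $\eta$ has finitely many simple closed orbits, and none passes through the origin.
\end{itemize}
Let $\mathcal{M}\subset[0,\infty)$ be the set of total actions of $\eta$, including $0$. It is closed and discrete.

Let $\beta\in\mathcal{B}$ equal $\alpha_0$ on $\{g\geq r\}$, with $r\geq4$. For $s=e^{-t}$ and $t\geq r-4$, define a contact form $\beta_s$ on $Y$ by
\begin{equation} \label{eq:close}
\beta_s=\begin{cases} s\,(\psi^0_t)^*\beta & \text{on } N_5,\\ \eta & \text{on } \{g\geq4\}\cup\{p\}.\end{cases}
\end{equation}
Both expressions equal $\alpha_0$ on the overlap. The family $\beta_s$ is smooth in $s$, and $\beta\leq\beta'$ implies $\beta_s\leq\beta'_s$.

The map $\psi^0_t$ identifies $(N_5,\beta_s)$ with $(N_{5+t},s\beta)$. The dilation $\delta_{-t}$ identifies $(\{r\leq g\leq5+t\},s\beta)$ with $(\{r-t\leq g\leq5\},\eta)$. Hence there is a strict identification
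\begin{equation} \label{eq:pieces}
(Y,\beta_s)\;\cong\;(N_r,\ s\beta)\ \cup\ \big(\Sp^{2n+1}\setminus\{g<r-t\},\ \eta\big),
\end{equation}
in which the two pieces are glued along their boundaries. In words, a tiny copy of $N_r$ replaces a tiny ball in the ellipsoid. The second piece lies in $Y\setminus N_0$.

\subsection{The asymptotics of the selector}

For $\beta\in\mathcal{B}$ and small $s>0$, set
\[ f_\beta(s)=c(\beta_s). \]
This function is locally Lipschitz. Let $\mathcal{O}_\beta\subset(0,\infty)$ be the set of total actions of those collections of closed orbits of $\beta$ that contain an orbit non--contractible in $Y$. By \eqref{eq:pieces} and Lemma \ref{lem:sard}, $\mathcal{O}_\beta$ has measure zero.

\begin{lemma} \label{lem:split}
The function $f_\beta$ is bounded as $s\to0$. For all small $s$, we have $f_\beta(s)\in\mathcal{M}+s\,\mathcal{O}_\beta$.
\end{lemma}
\begin{proof}
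Fix $\beta^0\in\mathcal{B}$ equal to $\alpha_0$ on $\{g\geq0\}$, and choose $A\geq1$ with $\beta\leq A\beta^0$. Lemma \ref{lem:dilate} gives $s(\psi^0_t)^*\beta\leq2A\beta^0$. Thus $\beta_s$ is bounded above by a form independent of $s$, and $f_\beta$ is bounded by (S1).

Consider a closed orbit of $\beta_s$ that meets both the first piece of \eqref{eq:pieces} and its complement. It contains a segment of an $\eta$--orbit that leaves the ball $\{g\leq r-t\}$ and returns to it. This ball meets vertical lines in intervals, so the segment must leave $\{g\leq5\}$. Its length tends to infinity as $t\to\infty$. Otherwise, a limit of such segments would be a closed orbit of $\eta$ through the origin.

For small $s$, these orbits are therefore too long to appear in the collection given by (S3). That collection consists of closed orbits of $s\beta$ and closed orbits of $\eta$. The latter avoid $N_0$, so they are contractible, and the non--contractible orbit is one of the former.
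\end{proof}

\begin{lemma} \label{lem:asymptotics}
For almost every small $s$, we have $f_\beta'(s)\in\mathcal{O}_\beta$. Moreover, there are $m_\beta\in\mathcal{M}$ and $L_\beta>0$ such that, for all small $s$,
\[ m_\beta\leq f_\beta(s)\leq m_\beta+L_\beta\,s . \]
\end{lemma}
\begin{proof}
Write $f=f_\beta$. For $m\in\mathcal{M}$, the function $u_m(s)=(f(s)-m)/s$ is locally Lipschitz. The derivative of such a function vanishes almost everywhere on the preimage of a null set. So $u_m'=0$, or equivalently $f'=u_m$, almost everywhere on $u_m^{-1}(\mathcal{O}_\beta)$. By Lemma \ref{lem:split}, these countably many sets cover all small $s$. Hence for almost every small $s$ there is $m(s)\in\mathcal{M}$ with
\begin{equation} \label{eq:ode}
f'(s)=\frac{f(s)-m(s)}{s}\in\mathcal{O}_\beta .
\end{equation}
In particular $f$ is increasing, so it has a limit $f(0^+)$.

Let $m_\beta$ be the largest element of $\mathcal{M}$ not exceeding $f(0^+)$. For small $s$, the value $f(s)$ lies below the next element of $\mathcal{M}$. Since $m(s)<f(s)$, this gives $m(s)\leq m_\beta$. By \eqref{eq:ode},
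\[ \frac{d}{ds}\,\frac{f(s)-m_\beta}{s}=\frac{m_\beta-m(s)}{s^2}\geq0 \]
almost everywhere. The non--negative function $(f(s)-m_\beta)/s$ is thus non--decreasing, so it is bounded as $s\to0$.
\end{proof}

\subsection{A uniform bound}

\begin{proposition} \label{prop:bound}
There are $\beta^*\in\mathcal{B}$ and $L>0$ with the following property. Every $\beta\in\mathcal{B}$ with $\beta\leq\beta^*$ has a closed orbit of period at most $L$ that is non--contractible in $Y$.
\end{proposition}
\begin{proof}
Since $\mathcal{M}$ is closed and discrete, we can choose $\beta^*\in\mathcal{B}$ minimising $m_\beta$. Put $L=L_{\beta^*}$.

If $\beta\leq\beta^*$, then $f_\beta\leq f_{\beta^*}$ for small $s$. Letting $s\to0$ gives $m_\beta\leq m_{\beta^*}$, and minimality forces equality. Therefore, for small $s$,
\[ \int_0^sf_\beta'=f_\beta(s)-m_\beta\leq f_{\beta^*}(s)-m_{\beta^*}\leq L\,s . \]
So $f_\beta'\leq L$ on a set of positive measure. By Lemma \ref{lem:asymptotics}, $\mathcal{O}_\beta$ contains a number not exceeding $L$.
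\end{proof}

\section{Existence of non--contractible periodic orbits in a punctured manifold} \label{sec:main}

\subsection{From selectors to orbits}

An arbitrary form on $Y\setminus C$ need not be bounded by any multiple of $\beta^*$. Dilating the end removes this difficulty.

\begin{theorem} \label{thm:selector}
Let $(Y,\xi)$ be a closed connected contact manifold with an action selector, and let $C\subset Y$ be small. Every complete contact form $\alpha$ on $(Y\setminus C,\xi)$ has a closed orbit that is non--contractible in $Y$.
\end{theorem}
\begin{proof}
If $C$ is empty, this is (S3). Otherwise, take $\beta^*$ and $L$ from Proposition \ref{prop:bound}, and choose $r\geq0$ with $\beta^*=\alpha_0$ on $\{g\geq r\}$. After applying a contactomorphism of $Y$, we may assume that
\[ p\in C\subset\{g>r+3\}\cup\{p\}. \]
Then $\alpha$ is defined on the compact set $N_{r+3}$. After multiplying $\alpha$ by a constant, we may assume that $\alpha<\beta^*$ there.

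Let $K$ be the union of the $\alpha$--orbit segments of length $L$ that start in $N_0$. Since $\alpha$ is complete, $K$ is a compact subset of $Y\setminus C\subset N$.

Let $\psi=\psi^r_t$. By Lemma \ref{lem:dilate}, $\psi^*\beta^*\geq\beta^*$ on all of $N$, and $\psi^*\beta^*=e^t\alpha_0$ on $\{g\geq r+3\}$. For $t$ large we therefore have $\alpha<\psi^*\beta^*$ on $K$. Using a cutoff function, choose a contact form $\beta'$ on $N$ such that:
\begin{itemize}
\item $\beta'=\alpha$ near $K$;
\item $\beta'\leq\psi^*\beta^*$, with equality outside a compact set.
\end{itemize}
Then $\psi_*\beta'$ belongs to $\mathcal{B}$ and $\psi_*\beta'\leq\beta^*$. The map $\psi$ is isotopic to the identity. So by Proposition \ref{prop:bound}, $\beta'$ has a closed orbit $\gamma$ of period at most $L$ that is non--contractible in $Y$.

This orbit passes through some point of $N_0$. The $\alpha$--orbit of that point stays in $K$ for time $L$, and near $K$ the two forms agree. Hence $\gamma$ is a closed orbit of $\alpha$.
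\end{proof}

\subsection{Finite covers}

We now find covers to which Proposition \ref{prop:nonzero} applies. We use geometrisation and the residual finiteness of $3$--manifold groups; see \cite{AFW} for both.

\begin{lemma} \label{lem:cover}
Let $Y$ be a closed connected oriented $3$--manifold that is neither $\Sp^3$ nor a connected sum of copies of $\Sp^1\times\Sp^2$ and $\T^3$. Then $Y$ has a finite cover with torsion in its first homology, or one whose Thurston norm is not identically zero.
\end{lemma}
\begin{proof}
The manifold $Y$ has an irreducible summand different from $\Sp^3$ and $\T^3$. Each finite cover of this summand is a summand of a finite cover of $Y$, and both properties pass from a summand to a connected sum. So we may assume that $Y$ is irreducible. There are three cases.

\textsl{The group $\pi_1(Y)$ is finite.} Take the cover corresponding to a non--trivial cyclic subgroup.

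\textsl{$Y$ has flat, Nil or Sol geometry.} Since $Y\neq\T^3$, it is finitely covered by a torus bundle with monodromy $A\neq\Id$. In the flat case, take the cover whose holonomy is a subgroup of prime order. The first homology of the bundle is $\Z\oplus\coker(A-\Id)$. Passing to a further cover replaces $A$ by a power. We may thus assume that $A$ has order $2$ or $3$, or else that $A\neq\Id$ and $A\equiv\Id \bmod 2$. In each case the cokernel has torsion.

\textsl{Otherwise,} $Y$ contains a submanifold $X$, closed or bounded by incompressible tori, that is hyperbolic or Seifert fibred over a hyperbolic orbifold. Let $\gamma$ be a non--contractible loop in $X$, chosen to be a regular fibre in the Seifert case. Take a homomorphism from $\pi_1(Y)$ to a finite group that does not kill $\gamma$. Let $Y'$ be the cover given by the preimage of the cyclic group generated by the image of $\gamma$. Then $\gamma$ lifts to a loop $\gamma'$ that is non--zero in $H_1(Y';\Z)$.

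If this class is torsion, we are done. If not, choose $\phi\in H^1(Y';\Z)$ with $\phi(\gamma')\neq0$. Let $X'$ be the component of the preimage of $X$ that contains $\gamma'$. The restriction of $\phi$ to $X'$ has positive Thurston norm. In the hyperbolic case this holds because the norm is non--degenerate. In the Seifert case the norm equals $|\phi(\gamma')|$ times the absolute value of the orbifold Euler characteristic of the base. The norm is additive under cutting along incompressible tori \cite[Proposition 3.5]{EN}, so $\phi$ has positive norm.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $Y'\to Y$ be the cover given by Lemma \ref{lem:cover}, with the lifted contact structure. By Propositions \ref{prop:nonzero} and \ref{prop:ech}, it has an action selector. The preimage $C'$ of $C$ is small, and a complete form on $Y\setminus C$ lifts to a complete form on $Y'\setminus C'$. Theorem \ref{thm:selector} gives a closed orbit that is non--contractible in $Y'$. Its projection is a closed orbit that is non--contractible in $Y$.
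\end{proof}

\begin{remark}
Reeb flows of contact foliations in closed manifolds are complete on every leaf. If a leaf is contactomorphic to one of the manifolds in Theorems \ref{thm:main} or \ref{thm:higher}, there is therefore a closed orbit in the leaf itself. The theorem of \cite{dPP}, under its different hypotheses, finds one in the closure of the leaf.
\end{remark}

\begin{remark}
Our results leave some cases undecided. Theorem \ref{thm:example} treats the tight $\Sp^3$, and Theorem \ref{thm:higher} treats the canonical structure on $\T^3$. We do not know which of the other contact manifolds excluded from Theorem \ref{thm:main} carry, once punctured, a complete Reeb flow without closed orbits. The overtwisted spheres are the first open case. Our argument needs a non--contractible orbit, since a contractible one could stay close to the puncture.
\end{remark}

\section{The higher dimensional case} \label{sec:higher}

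Theorem \ref{thm:selector} holds in every dimension, and symplectic homology provides selectors for it. We recall the standard facts, with $\Z/2$ coefficients \cite{Vi,We,BK}.

Let $W$ be a Liouville domain with connected boundary $(Y,\xi)$. A contact form $\beta$ for $\xi$ determines a domain $W_\beta$ in the completion of $W$. Let $a$ be a non--trivial free homotopy class of loops in $W$, and let $\sigma$ be a non--zero element of the summand $SH_a(W)$. Define
\[ c_\sigma(\beta)=\inf\big\{T:\ \sigma\text{ is in the image of }SH_a^{<T}(W_\beta)\to SH_a(W)\big\}. \]
This satisfies (S1) and (S2), and it is the period of a closed orbit of $\beta$ in the class $a$. So it is an action selector, and Theorem \ref{thm:selector} gives the following.

\begin{theorem} \label{thm:liouville}
Let $W$ be a Liouville domain with connected boundary and with $SH_a(W)\neq0$ for some non--trivial free homotopy class $a$. If $C\subset\partial W$ is small, every complete Reeb flow on $\partial W\setminus C$ has a closed orbit.
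\end{theorem}

Now let $Q$ be closed, with a Riemannian metric $h$ and associated contact form $\alpha_h$ on $S^*Q$. The group $SH_a(D^*Q)$ is the homology of the component $a$ of the free loop space of $Q$. This isomorphism takes the action filtration to the length filtration \cite{We}. So each loop $\gamma$ in $a$ defines a non--zero class $\sigma$ with $c_\sigma(\alpha_h)\leq\operatorname{length}_h(\gamma)$. By (S1), we conclude:
\begin{itemize}
\item[($*$)] if $Q$ is closed, $\gamma$ is non--contractible and $\beta\leq\alpha_h$, then $\beta$ has a closed orbit of period at most $\operatorname{length}_h(\gamma)$ whose projection is freely homotopic to $\gamma$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:higher}]
Part i.\ is Theorem \ref{thm:liouville} for $W=D^*Q$.

For part ii., let $K\subset Q$ be a compact set that meets every loop in the non--trivial class $a$. Enlarge $K$ so that it contains a loop $\gamma$ in $a$. Let $\alpha$ be a complete form on $S^*Q$. Choose a metric $h$ with $\alpha<\alpha_h$ over $K$, and let $L=\operatorname{length}_h(\gamma)$. The orbit segments of length $L$ that start over $K$ fill a compact set $\widetilde K$. Choose a compact connected domain $Q'\subset Q$ with smooth boundary whose interior contains the projection of $\widetilde K$.

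Let $DQ'$ be the double of $Q'$, with the folding map $DQ'\to Q'$. Choose a contact form $\beta$ on $S^*DQ'$ that agrees with $\alpha$ near both copies of $\widetilde K$. Choose also a metric $h'$ on $DQ'$ that equals $h$ near the first copy of $\gamma$ and is large enough that $\beta\leq\alpha_{h'}$. This copy of $\gamma$ is non--contractible, because it folds to $\gamma$.

By ($*$), $\beta$ has a closed orbit of period at most $L$ whose projection folds to a loop in $a$. That loop meets $K$, so the orbit passes over one of the two copies of $K$. It then stays in the corresponding copy of $\widetilde K$, and is a closed orbit of $\alpha$.
\end{proof}

\end{document}
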